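\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Triangulated surfaces in a Teichm\"uller ball]{Optimal bounds for the number of triangulated surfaces in a Teichm\"uller ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
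Vasudevan proved that a Teichm\"uller unit ball in the moduli space $\M_g$ contains at most $C^T$ surfaces glued from $T$ equilateral triangles. We improve this to $C^g(12\sqrt3)^{T/2}(T/g)^{(5g-7)/2}$, for every genus, every $T$ and every ball. We prove a matching lower bound, once $T/g$ exceeds a constant, for every ball of a fixed radius centered in the thick part. Thus triangulated surfaces are evenly distributed over the thick part up to a factor that is exponential in the genus and independent of the number of triangles. The proofs explore a triangulation along a Brownian path.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A triangulated surface is a closed Riemann surface assembled from unit equilateral triangles. This paper counts the triangulated surfaces near a given point of moduli space, with an error that does not depend on the number of triangles. The subject goes back to a question of Brooks and Makover \cite{BM}, also raised by Mirzakhani \cite{Mir}.

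\begin{question}
How evenly are the surfaces of genus $g$ with $T$ triangles spread over $\M_g$?
\end{question}

Vasudevan \cite{Vas} showed that a Teichm\"uller ball of radius $r$ contains at most $C^{T+rg}$ of them. She also showed that every unit ball centered in the thick part contains a surface with $O(g)$ triangles. Covering the thick part takes $e^{O(g)}g^{2g}$ unit balls \cite{FKM}, so the natural error is a factor $e^{O(g)}$. Her upper bound has this precision when $T=O(g)$. For larger $T$ its error is $e^{O(T)}$, and once $T/(g\log g)$ is large it does not exclude that all the surfaces lie in one ball.

\begin{question}
Does an even distribution, up to a factor $e^{O(g)}$, persist for all $T$?
\end{question}

We show that it does. Here is a simple form of the answer.

\begin{theorem}\label{simple}
Among all triangulated surfaces of genus $g\ge2$ with $T$ triangles, the proportion lying in any one Teichm\"uller unit ball is at most $C^gg^{-2g}$, where $C$ is a universal constant.
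\end{theorem}

Below, $C$ and $c$ are positive constants that may change from line to line and never depend on $g$ or $T$.

\subsection{Statement of main results}
Throughout, $g\ge2$ and $T\ge4g-2$ is even. Put
\[
\lambda=(12\sqrt3)^{1/2},\qquad F_g(T)=\lambda^T(T/g)^{(5g-7)/2}.
\]

\begin{theorem}\label{upper}
Every Teichm\"uller ball of radius $r$ in $\M_g$ contains at most $C^{(1+r)g}F_g(T)$ triangulated surfaces with $T$ triangles. The constant $C$ is universal.
\end{theorem}

\begin{theorem}\label{lower}
For every $\ell>0$ there are $r_0$ and $C$ with the following property. If $X\in\M_g$ has systole at least $\ell$ and $T\ge Cg$, then the Teichm\"uller ball of radius $r_0$ about $X$ contains at least $C^{-g}F_g(T)$ triangulated surfaces with $T$ triangles.
\end{theorem}

\begin{cor}\label{total}
There are $e^{O(g)}g^{2g}F_g(T)$ triangulated surfaces of genus $g$ with $T$ triangles, uniformly in $T$. Each ball in Theorem \ref{lower} contains a proportion $e^{O(g)}g^{-2g}$ of them.
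\end{cor}

\begin{remark}
Since $(T/g)^g\le e^T$, Theorem \ref{upper} contains the bound $C^{T+rg}$. By Theorem \ref{lower}, neither the base $\lambda$ nor the exponent $(5g-7)/2$ can be lowered, in any genus.
\end{remark}

\begin{remark}
As in \cite{BM,BL}, loops and multiple edges are allowed. Theorem \ref{upper} then holds for every smaller class of triangulations too.
\end{remark}

\begin{remark}
We do not determine the factor $e^{O(g)}$, and we do not prove Theorem \ref{lower} for arbitrarily small radii.
\end{remark}

\subsection{Key ideas in the proof of Theorem \ref{upper}}
There are three parts.
\begin{enumerate}
\item At the cost of a factor $C^g$, we may assume that all triangles are small in the hyperbolic metric. This is done by local surgery in Section \ref{sfine}.
\item We reveal the triangles one at a time, filling in any disk that gets enclosed. After $2g-1$ steps that change the topology, only annuli remain. Each such step costs $(T/g)^{3/4}$ for its time and $(T/g)^{1/2}$ for its position, provided we know roughly where it happens. This count is in Section \ref{speel}.
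\item We reveal triangles in the order in which a Brownian motion meets them. The motion can be run knowing only the revealed triangles. By conformal invariance, it follows any prescribed path of hyperbolic length $O(g)$ with probability at least $c^g$. So we can dictate where the topology changes. This is Section \ref{sbrown}.
\end{enumerate}

\subsection{Key ideas in the proof of Theorem \ref{lower}}
The proof of the upper bound shows that the vertices of many genus $2$ surfaces are spread out in the hyperbolic metric. From these surfaces we cut building blocks with controlled conformal geometry. An entropy argument shows that the blocks can be reassembled in the pattern of any thick surface, with a loss of only $C^g$. This is Section \ref{slower}.

\subsection{Comments and references}
The closest earlier work is \cite{Vas}, which uses translation surfaces and Hodge theory. We borrow from it a covering bound for Teichm\"uller balls and a replacement for vertices of high degree. Total numbers of triangulations were estimated by Gao \cite{Gao} for fixed genus and by Budzinski and Louf \cite{BL} up to a factor $e^{o(T)}$.

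Revealing a triangulation face by face is called peeling, and is due to Watabiki \cite{Wat} and Angel \cite{Ang}. In the planar case, Benjamini and Curien \cite{BC} peeled along a random walk. Curien \cite{Cur} peeled along $\mathrm{SLE}_6$ to study the conformal structure considered here. Our Brownian exploration follows these ideas. Our exact formulas come from Krikun \cite{Kri}. Lemma \ref{entropy} is a statement of the kind familiar from dependent random choice \cite{CFS}, and we prove it by the entropy method of \cite{KR,LS}.

\section{Preliminaries}

\subsection{Triangulated surfaces}
A triangulated surface $S$ is a connected closed oriented surface obtained by gluing in pairs the sides of $T$ unit equilateral triangles. In genus $g$ it has $T/2+2-2g$ vertices, and its flat metric defines a point $\Phi(S)\in\M_g$. For $U\subset\M_g$, let $\N(T,U)$ be the number of isomorphism classes of such $S$ with $\Phi(S)\in U$. Since $S$ has at most $84(g-1)$ automorphisms, their effect on counts of decorated surfaces is absorbed in factors $C^g$.

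Unless we say otherwise, areas and diameters are hyperbolic, and diameters are measured after lifting to the universal cover. The \emph{dual distance} between triangles is their distance in the dual graph.

\subsection{Teichm\"uller balls and models}
We use three known facts.
\begin{enumerate}
\item[(T1)] A ball of radius $r$ in $\M_g$ is covered by $C^{(1+r)g}$ unit balls \cite[\S3.10]{Vas}.
\item[(T2)] A $K$-quasiconformal homeomorphism between closed hyperbolic surfaces has a lift whose modulus of continuity depends only on $K$. It is homotopic to a $C(K)$-bi-Lipschitz homeomorphism \cite{DE}.
\item[(T3)] If marked surfaces satisfy $\Ext_Y(\gamma)\le K\Ext_X(\gamma)$ for all simple closed curves $\gamma$, then their Teichm\"uller distance is at most $\frac12\log K$ \cite{Ker}.
\end{enumerate}

\begin{definition}
A \emph{model} is a closed oriented surface $M$ cut into annuli, called \emph{tubes}, and connected \emph{pieces} of negative Euler characteristic. Each piece $Y$ is tiled by at most $C_0|\chi(Y)|$ unit squares, at most $C_0$ of which meet at a vertex. Along each boundary component the tiling contains a cylinder $[0,10]\times\mathbb R/8\mathbb Z$, and these cylinders are disjoint. The first coordinate is the \emph{height}, and it vanishes on $\partial Y$. A hyperbolic surface is \emph{$L$-modelled on $M$} if it is identified with $M$ by an orientation preserving homeomorphism that is locally $L$-bi-Lipschitz on the pieces.
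\end{definition}

\begin{lemma}\label{model}
For suitable universal $C_0$ and $L_0$, all surfaces in a given unit ball of $\M_g$ are $L_0$-modelled on a single model.
\end{lemma}

\begin{proof}
Let $X$ be the center. In the collar of each very short geodesic, take as a tube the part where the equidistant circles are shorter than a fixed small constant. By the collar theorem \cite{Bus}, the remaining pieces have uniformly bounded geometry, with standard annuli along their boundaries. They can therefore be triangulated with side lengths and angles bounded above and below. Cut each triangle into three quadrilaterals. This gives a model for $X$, and (T2) extends it to the ball.
\end{proof}

\subsection{Enumeration}
For fixed $g$, Gao's asymptotic formula \cite{Gao} gives
\begin{equation}\label{gao}
c_gF_g(T)\le\N(T,\M_g)\le C_gF_g(T).
\end{equation}

Let $\mathsf D(p,m)$ and $\mathsf A(p,q,m)$ count triangulations of the disk and of the annulus with $m$ inner vertices and simple, disjoint, rooted boundaries of lengths $p$ and $p,q$. A single edge counts as a disk with $p=2$. Put $t_c=\lambda^{-2}$ and
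\[
\pi_k(m)=\frac{k}{k+3m/2}\binom{k+3m/2}{m}\Big(\frac23\Big)^m\Big(\frac13\Big)^{k+m/2}.
\]
By Lagrange inversion for $\mathcal B=1+z\mathcal B^{3/2}$, the $\pi_k$ are probability distributions on $\{0,1,\dots\}$ with $\pi_k*\pi_l=\pi_{k+l}$. Stirling's formula gives
\begin{equation}\label{pi}
\pi_k(m)\le Ck(k+m)^{-3/2}e^{-ck^2/(k+m)}\le C/(m+1),
\end{equation}
and $\pi_k(m-1)\ge ckm^{-3/2}$ for $m\ge k^2$. Krikun's formula \cite[Theorem 1]{Kri} reads
\[
t_c^m\mathsf D(p,m)=\frac{t_c3^p}{2m}\binom{2p}p\pi_p(m-1),\qquad
t_c^m\mathsf A(p,q,m)=\frac{3^{p+q}pq}{2(p+q)}\binom{2p}p\binom{2q}q\pi_{p+q}(m),
\]
with $m\ge1$ in the first identity. Consequently
\begin{gather}
t_c^m\mathsf A(p,q,m)\le12^{p+q}\pi_{p+q}(m),\label{annulus}\\
t_c^m\mathsf D(p,m)\le C12^pm^{-9/4},\qquad
t_c^m\mathsf D(p,m)\ge c12^p\sqrt p\,m^{-5/2}\quad\text{if }m\ge p^2.\label{disk}
\end{gather}
Finally, write $t\in(0,t_c]$ as $h(1+8h)^{-3/2}$ with $0<h\le1/4$, and put $y_-=h/(1+8h)$ and $y_+=1/(4+32h)$. The disk generating function \cite[\S2.2]{Kri} is given by
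\begin{equation}\label{gf}
\frac ty+\frac2y\sum_{p,m}\mathsf D(p,m)t^my^p=1-\frac ty\Big(\frac y{y_-}-1\Big)\sqrt{1-\frac y{y_+}}\qquad(0<y\le y_+).
\end{equation}

\section{Approximating triangulated surfaces with fine triangulations}\label{sfine}

Call $S$ \emph{$\eps$-fine} if all its triangles have diameter at most $\eps$. Let $\N_\eps(T,U)$ count the $\eps$-fine surfaces. In this section we bound $\N$ in terms of $\N_\eps$.

\subsection{Large vertices}
For a vertex $w$, let $\St w$ be the union of the triangles at $w$. Let $O_w$ be the immersed disk formed by the sectors of flat radius $2/3$ in the corners at $w$. Every triangle is covered by its three sectors.

\begin{lemma}\label{lengtharea}
If $f$ is a $K$-quasiconformal homeomorphism from $S$ to a hyperbolic surface, then $(\diam f(O_w))^2\le CK\deg w\cdot\area f(\St w)$.
\end{lemma}

\begin{proof}
The flat circles about $w$ with radii in $[2/3,\sqrt3/2]$ have flat length at most $\deg w$ and cover each point of $\St w$ at most three times. By Cauchy--Schwarz, one of them has an image of squared length at most $CK\deg w\cdot\area f(\St w)$. The lifted map on the disk inside this circle is open, so that length bounds the diameter of its image.
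\end{proof}

Fix $\eps_1>0$ and call $w$ \emph{large} if $\diam O_w\ge\eps_1$. Each surgery below comes with a $K_0$-quasiconformal map $f\colon S\to S'$, where $K_0$ is universal. Let $U^+$ be the closed $\frac12\log K_0$-neighborhood of $U$. By Lemma \ref{lengtharea} and (T2),
\begin{equation}\label{large}
\area f(\St w)\ge c(\eps_1)/\deg w\qquad\text{for large }w.
\end{equation}
Taking $f$ to be the identity shows that at most $C(\eps_1)g$ large vertices have degree below $8$. Let $\LL$ be the set of the other large vertices, and let $D(S)$ be the sum of their degrees.

\begin{lemma}\label{rare}
The number of surfaces counted by $\N(T,U)$ with $D(S)=D$ is at most
\[
C(\eps_1)^ge^{-cD}\max_{T\le T'\le2T}\lambda^{T-T'}\N(T',U^+).
\]
\end{lemma}

\begin{proof}
A \emph{leaf} is a vertex of degree one. It lies in a \emph{folded} triangle, two of whose sides are glued together. Let $a$ be the number of leaves adjacent to $\LL$. As $a\le D$, we may fix $a$. Put $k=\lfloor D/10^4\rfloor$.

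Suppose $a<D/100$. Choose $k$ corners at $\LL$ in distinct triangles, which can be done in at least $(D-3k)^k/k!$ ways. At each corner, open the preceding side into a $2$-gon. Fill it with two triangles by drawing a loop at the vertex of the corner, with a new leaf inside. The result $S'$ has $T'=T+2k$ triangles. Given $S'$ and $\LL$, the surgery is undone by naming the $k$ new leaves, in at most $(a+k)^k/k!$ ways. The ratio of the two counts is at least $98^k\ge(4\lambda^2)^k$.

Suppose $a\ge D/100$. Exactly $D-a$ half-edges at $\LL$ separate two distinct triangles. Choose $k$ of them whose pairs of triangles are disjoint, in at least $(D-a-10k)^k/k!$ ways, and flip their edges. Now $T'=T$. Each chosen half-edge becomes a corner at $\LL$, and flipping the sides opposite these corners undoes the surgery. The surface $S'$ has at most $D+2k$ corners at $\LL$. At least $2(a-2k)$ of them lie in untouched folded triangles and face a side that cannot be flipped. So there are at most $(D-2a+6k)^k/k!$ ways back. Since $a-16k\ge D/200$, the ratio is at least $1.005^k$.

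In both cases the ratio is at least $c\lambda^{T'-T}e^{cD}$. Also $S'$ is $K_0$-quasiconformal to $S$, because we apply one fixed piecewise affine map on each of several disjoint triangles or rhombi.

It remains to recover $\LL$ from $S'$. Let $\sigma(w)$ be the area of the triangles of $S'$ within dual distance $2$ of a triangle at $w$. Then $\sum_w\sigma(w)\le Cg$, and $\sigma(w)\ge c(\eps_1)/\deg_Sw$ for $w\in\LL$ by \eqref{large}. Given $\eta>0$, choose $A$ with $Ac(\eps_1)/d\ge e^{-\eta d}$ for all $d\ge1$. Then $\prod_{w\in\LL}A\sigma(w)\ge e^{-\eta D}$. The sum of these products over all sets of vertices is at most $e^{CAg}$. So there are at most $e^{\eta D+CAg}$ candidates for $\LL$. Take $\eta$ small.
\end{proof}

\subsection{Refinement}

\begin{lemma}\label{refine}
For every $\eps>0$ there is $\eps_1>0$ such that, for every $K$, the number of surfaces counted by $\N(T,U)$ with $D(S)\le Kg$ is at most
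\[
C^g\max_{T\le T'\le T+Cg}\N_\eps(T',U^+),\qquad C=C(\eps,K).
\]
\end{lemma}

\begin{proof}
To \emph{subdivide a set $\Lambda$ of triangles to depth $J$}, cut each triangle at dual distance $i\le J$ from $\Lambda$ into $4^{J-i}$ equal triangles. If a resulting or uncut triangle has new vertices at midpoints of its sides, cut it into two, three or four by a fixed rule. Then make all triangles equilateral. Only finitely many shapes occur, so the dilatation is bounded independently of $J$.

Let $\Lambda$ be the set of triangles with a large vertex, so that $|\Lambda|\le Cg$. Subdivide it to depth $2$. The stars of the vertices of $\LL$ are now disjoint embedded disks. By \cite[\S5.1]{Vas}, for $d\ge8$ the star of degree $d$ has a uniformly quasiconformal map, isometric on the boundary, to a triangulated disk with bounded degrees and at most $Cd$ triangles. Make these replacements, and call the result $S_1$. Let $\Lambda_1$ be the set of triangles of $S_1$ coming from $\Lambda$. Subdivide it to depth $J$ to get $S'$. The composite map $f\colon S\to S'$ is $K_0$-quasiconformal, and at most $C(J)|\Lambda|$ triangles were added.

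We check that $S'$ is fine. A triangle of $S_1$ outside $\Lambda_1$ comes from a triangle of $S$ with diameter at most $3\eps_1$. A triangle of $\Lambda_1$ either comes from a subset of $O_w$ with $w$ not large, or has three vertices of bounded degree. In the latter case, the Schwarz lemma on the cones of flat radius $\sqrt3/2$ about its vertices shows that its $4^J$ parts have diameter at most $C2^{-cJ}$ in $S_1$, with universal constants. By (T2), $S'$ is $\eps$-fine if $\eps_1$ is small and $J$ is large in terms of $\eps$.

Let $Z$ be the set of triangles of $S'$ that come from altered triangles, so $|Z|\le Cg$. We can recover $S$ from $S'$ and $Z$ by marking, inside $Z$, the edges and vertices of the intermediate triangulations and the inserted disks. There are at most $C^g$ markings. To count the sets $Z$, note that each component $Z_0$ of $Z$ in the dual graph contains $f(\St w)$ for some large $w$ with $\deg w\le3|Z_0|$. So $\area Z_0\ge c/|Z_0|$ by \eqref{large}, and
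\[
\prod_{Z_0}18^{-|Z_0|}\area Z_0\ge c^g.
\]
A triangle lies in at most $9^j$ connected sets of $j$ triangles. Hence the sum of these products over all sets of triangles is at most $\exp(\area S')\le e^{4\pi g}$. So there are at most $C^g$ candidates for $Z$.
\end{proof}

\begin{cor}\label{reduction}
Fix $\eps$ and $g$. Let $U$ range over the unit balls of $\M_g$, or let $U=\M_g$. If $\N_\eps(T,U)\le AF_g(T)$ for all $T$ and $U$, then $\N(T,U)\le C(\eps)^gAF_g(T)$ for all $T$ and $U$.
\end{cor}

\begin{proof}
The supremum $A'$ of $\N(T,U)/F_g(T)$ is finite by \eqref{gao}. Lemmas \ref{rare} and \ref{refine} and (T1) give $A'\le C(\eps,K)^gA+C(\eps)^ge^{-cKg}A'$. Choose $K=K(\eps)$ so that the last coefficient is at most $1/2$.
\end{proof}

\section{Upper bounds for peeling explorations}\label{speel}

\subsection{Peeling}
A \emph{root} of $S$ is an oriented edge that is not a loop. We grow an \emph{explored} subcomplex $E$, starting from the root. Cutting $S$ along $E$ leaves triangulated surfaces with boundary, the \emph{holes}. Their boundary components are the \emph{cycles}, and the edges of the cycles are \emph{active}. Initially there is one cycle, of length $2$. In all our explorations, no hole is a disk.

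To \emph{peel} an active edge is to add to $E$ the triangle behind it. The step is \emph{ordinary} in two cases.
\begin{itemize}
\item The apex of the triangle is a new vertex. We put $\Delta=1$ and $V=1$.
\item The apex lies on the same cycle, $k\ge0$ edges to the left or right, and the triangle cuts off on that side a disk of perimeter $k+1$. The disk is \emph{swallowed}, that is, added to $E$. We put $\Delta=-k$ and let $V$ be its number of inner vertices.
\end{itemize}
Thus $\Delta$ is the change in length of the cycle, and the \emph{volume} $V$ is the number of new vertices. The record of an ordinary step includes the side and the triangulated disk.

Every other step is \emph{essential}. Its apex is the initial corner of an active edge, the \emph{target}, and the target determines the step. An essential step splits one cycle or merges two, and adds one to their total length. Ordinary steps preserve the homotopy type of $E$. An essential step attaches to $E$ an essential arc of a hole, so it enlarges the image of $\pi_1E$ in $\pi_1S$.

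Give an ordinary step the weight $\nu=t_c^V12^\Delta$. By \eqref{gf} at $t=t_c$ and $y=1/12$, this is a probability distribution. A \emph{segment} $\omega$ is a finite sequence of ordinary steps. We extend $\nu$ multiplicatively and $\Delta,V$ additively. Let $\osc\omega$ be the difference between the largest and smallest partial sums of $\Delta$, including the empty sum.

\begin{lemma}\label{walk}
There is $c_0>0$ such that the following hold for $0<s\le1$ and $u\ge1$.
\begin{enumerate}
\item[(a)] $\sum_\omega\nu(\omega)\exp(c_0\sqrt s\,\osc\omega-sV(\omega))\le Cs^{-3/4}$.
\item[(b)] In an independent sequence of steps with law $\nu$, the longest initial segment of volume at most $u$ has oscillation at least $x$ with probability at most $Ce^{-cx/\sqrt u}$.
\item[(c)] For a single step, $\sum_{V\le u}\nu V\le Cu^{1/4}$.
\item[(d)] Let $G(P,V)$ be the total weight of the segments of volume $V$ whose nonempty partial sums are positive and end at $P$. Then $G(P,V)\le CPV^{-3/2}e^{-cP^2/V}$.
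\end{enumerate}
\end{lemma}

\begin{proof}
The expectation $\psi(\theta,s)$ of $e^{\theta\Delta-sV}$ for one step is \eqref{gf} with $t=t_ce^{-s}$ and $y=e^{-\theta}/12$. Here $1-4h\asymp\sqrt s$, and
\[
\frac1{12}-y_-=\frac{1-4h}{12(1+8h)},\qquad y_+-\frac1{12}=\frac{1-4h}{6(1+8h)}.
\]
So $1-\psi(\theta,s)\asymp s^{3/4}$ for $|\theta|\le\theta_0=c\sqrt s$. Taking $\theta=0$ and $s=1/u$ gives (c).

Along an independent sequence, $e^{\pm\theta_0\Delta-sV}$ are supermartingales. Hence the volume $V_x$ at the first time the oscillation reaches $x$ satisfies $\mathbb Ee^{-sV_x}\le2e^{-\theta_0x/2}$. With $s=1/u$ this gives (b). Summing over all continuations gives
\[
\sum_{\osc\omega\ge x}\nu(\omega)e^{-sV(\omega)}\le\frac{2e^{-\theta_0x/2}}{1-\psi(0,s)},
\]
which proves (a).

Reversed in time, the segments in (d) are first passages to level $P$. Since $\psi=1$ at $y=y_-$, optional stopping gives $\sum_VG(P,V)e^{-sV}=(12y_-)^P$. As $t=y_-\sqrt{1-8y_-}$, Lagrange inversion gives
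\[
G(P,V)=\frac PV\binom{3V/2-P-1}{V-P}\Big(\frac23\Big)^{V-P}\Big(\frac13\Big)^{V/2}.
\]
This is $P/V$ times the mass at $V-P$ of a negative binomial law with mean $V$ and variance $3V$. Stirling's formula gives (d).
\end{proof}

\subsection{Counting explorations}
Let $n=2g-1$. We stop after $n$ essential steps, and write $\omega^j$ for the segment preceding the $j$th. Fix a decomposition $n=n_1+n_2+\cdots$ into positive integers. It divides the exploration into \emph{stages}: stage $i$ ends with its $n_i$th essential step.

A \emph{rule} is a deterministic procedure that chooses the next edge to peel from the history of the exploration, and pairs up the cycles at the end. A rooted surface \emph{obeys} the rule if the following hold.
\begin{enumerate}
\item[(P1)] At the end all holes are annuli, bounded by the pairs given by the rule.
\item[(P2)] Consider the cycle about to be peeled at the first essential step of stage $i$. The targets of that stage are distinct edges of this cycle, and they are used in the order in which they were created.
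\item[(P3)] For $i\ge2$, the length $P_i$ of this cycle is at most $3\osc\omega$, where $\omega$ is the first segment of stage $i$.
\end{enumerate}

\begin{prop}\label{count}
At most $C^g(T/g)F_g(T)$ rooted surfaces of genus $g$ with $T$ triangles obey a given rule.
\end{prop}

\begin{proof}
Such a surface is determined by its segments, one set of targets for each stage, and the final annuli. Put $s=g/T$ and $\delta=c\sqrt s$ with $c$ small. Since $\binom Pk\le\delta^{-k}e^{\delta P}$, and by (P3), the number of choices of targets is at most
\[
C^g\delta^{1-n}P_1e^{\delta P_1}\prod_{j\ge2}e^{\delta\osc\omega^j},\qquad P_1=2+\Delta(\omega^1).
\]
Let $V_*\le T/2$ be the number of vertices. The annuli have total perimeter $k=2+n+\sum\Delta(\omega^j)$, and they have $m'=V_*-2-\sum V(\omega^j)$ inner vertices. By \eqref{annulus} and the convolution property, there are at most $t_c^{-m'}12^k\pi_k(m')$ choices for them. As $e^{sV_*}\le e^g$, this is at most
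\[
C^g\lambda^T\pi_k(m')\prod_j\nu(\omega^j)e^{-sV(\omega^j)}.
\]

Fix $\omega^2,\dots,\omega^n$ and sum over $\omega^1$. After prefixing two steps with $\Delta=1$, it is a segment as in Lemma \ref{walk}(d). So for some integers $d$ and $m$, its contribution is at most
\[
C\sum_{P,V}G(P,V)Pe^{\delta P-sV}\pi_{P+d}(m-V)\le C\sum_{P,V}P^2V^{-3/2}e^{-cP^2/V}\pi_{P+d}(m-V),
\]
where $V\le m$ and $P+d\ge1$. We used $\delta P-sV\le\delta^2P^2/(4sV)$. The last sum is bounded. Indeed, for $V\ge m/2$ the coefficient of $\pi$ is at most $Cm^{-1/2}e^{-c'P^2/m}$, and we sum first over $V$ and then over $P$. For $V<m/2$ we have $\pi\le C/m$ by \eqref{pi}, and the sum of the coefficients over $P$ is bounded for each $V$.

By Lemma \ref{walk}(a), each remaining segment contributes $Cs^{-3/4}$. The total is at most
\[
C^g\lambda^T(\delta^{-1}s^{-3/4})^{n-1}\le C^g\lambda^T(T/g)^{5(g-1)/2}.\qedhere
\]
\end{proof}

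\section{Upper bounds for triangulated surfaces via Brownian motion}\label{sbrown}

The goal of this section is the following statement, from which Theorem \ref{upper} will follow.

\begin{prop}\label{finecount}
For every $L$ there are $\eps$ and $C$ such that, for every model $M$, at most $C^gF_g(T)$ surfaces with $T$ triangles are $\eps$-fine and $L$-modelled on $M$.
\end{prop}

\subsection{The walker}
A \emph{driving path} is a planar Brownian motion started at the midpoint of an edge of the triangular lattice. Almost surely it avoids the lattice points. It can then be rolled onto every rooted triangulated surface, starting from the midpoint of the root, the \emph{root point}. We call the resulting path the \emph{walker}. Whenever the walker is on an active edge we peel that edge, beginning with the left side of the root.

The walker always stays in $E$. So for a fixed driving path, the next edge to be peeled is determined by the history. Each active edge belongs to a peeled triangle, and each peeled triangle meets the walker's path.

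For fixed $S$, the walker is a time change of hyperbolic Brownian motion on $\Phi(S)$. We say that it \emph{follows} a path, called a \emph{route}, if the two stay within distance $\eps$ of each other after reparametrization.

\begin{lemma}\label{follow}
Starting at any stopping time, the walker follows a given route of length $l$ from its current position with conditional probability at least $c(\eps)^{1+l}$.
\end{lemma}

\begin{proof}
Lift to the hyperbolic plane and take points $x_i$ along the route, spaced at most $\eps/10$ apart. From $B(x_i,\eps/100)$, Brownian motion reaches $B(x_{i+1},\eps/100)$ before leaving $B(x_i,\eps/2)$ with probability bounded below. Apply the strong Markov property.
\end{proof}

Our routes are built from finitely many local pictures in uniformly bi-Lipschitz coordinates, and $\eps$ is small compared with all features of these pictures. A \emph{lap} around a circle is a route that runs once around it and then crosses its own beginning transversally. A walker following a lap traces a closed curve close to the circle.

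\begin{lemma}\label{lap}
Suppose that, on an $\eps$-fine surface, the walker has followed a lap. Let $R$ be a rectangle of fixed size that the lap crosses once, from left to right, away from its closing point and from the rest of the walker's path. If one side of this passage is entirely explored, then the cycles cross $R$ from left to right at most once.
\end{lemma}

\begin{proof}
Push the cycles slightly into the holes, so that they are simple and miss $E$. Two crossings would lie on the same side of the passage. The nearer one would separate the farther one from every point of the walker's path in the middle third of $R$. But at the vertical midline of $R$, the farther one runs alongside a peeled triangle. This triangle is small, meets the path, and misses the nearer crossing. This is a contradiction.
\end{proof}

\subsection{Stages}
Identify $S$ with $M$. We say that the root is \emph{in a tube} if the root point lies in that tube or at height at most $1$ next to it. Otherwise we change the identification by a uniformly bi-Lipschitz isotopy, fixing heights at most $1/2$, so that the root point is the center of a square outside the cylinders. There are at most $Cg$ tubes and squares. Fix one as the position of the root.

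Stage $1$ is devoted to the tube or piece containing the root. For a tube we put $n_1=1$. Each later stage is devoted to a new piece, which borders the root's tube or is joined by a tube to an earlier piece. The corresponding boundary component is its \emph{entrance}. We continue until all pieces are used.

We draw a graph $\Gamma_Y$ in each piece $Y$. Discard the points of height less than $8$. Regard the boundary components other than the entrance as vertices of the dual graph, and take a spanning forest rooted at them. Delete the edges dual to this forest from the $1$-skeleton. If there is no such boundary component, then $Y$ has positive genus. In that case delete the edges dual to a spanning tree, and one more nonseparating edge off the entrance circle at height $8$. In both cases $\Gamma_Y$ is connected, and its complement in $Y$ consists of annuli.

Choose a maximal set of edges of $\Gamma_Y$, off the entrance circle, whose removal leaves it connected. These are the \emph{gaps}, and the rest is the \emph{trunk}. The trunk is a tree, or has the entrance circle as its only cycle. Let $n_i$ be the number of gaps. It is $|\chi(Y)|$ if $Y$ has an entrance and $|\chi(Y)|+1$ otherwise, so $\sum n_i=2g-1=n$. Order the gaps. In each gap choose one half, and attach a short crossbar to it at the midpoint. This half with its crossbar is the \emph{stub}.

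These data define subsurfaces $\Sigma_1\subset\dots\subset\Sigma_n$. Start from the root's tube extended to height $3$, which is then $\Sigma_1$, or from a disk about the root point joined to a corner of its square. On beginning a piece, add the annulus leading to its entrance circle, if it has one, and a thin neighborhood of its trunk and stubs. This changes the current subsurface only by an isotopy. Then add thin bands along the gaps, one at a time, increasing the index each time. Each $\Sigma_j$ is incompressible with $\pi_1$ of rank $j$, and $M\setminus\Sigma_n$ is a union of annuli.

We will maintain the following property.
\begin{equation}\label{inv}
\text{After the $j$th essential step, $E\subset\Sigma_j$, and the inclusion is a homotopy equivalence.}
\end{equation}
As long as the peeled triangles stay in $\Sigma_j$, or in an isotopic enlargement, all steps are ordinary and this property persists. It puts the cycles in bijection with the components of $\partial\Sigma_j$. In particular, at the start of a stage $i\ge2$, one cycle faces the entrance across an annulus. Call it the \emph{front}.

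At the start of each stage $i\ge2$, we restart the walker at the root point with a fresh driving path. Until the first essential step of the stage, we peel only edges of the front. If the walker hits any other active edge in this period, we restart it again.

\subsection{Routes}\label{routes}
We say that $S$ is \emph{steered} if the walker behaves as follows.

\smallskip
\emph{Beginning.} If the root is in a tube, the walker runs freely until it reaches height $2$ at either end, and then follows a lap at that height. An essential step occurs by the end of the lap. It ends stage $1$, and \eqref{inv} and (P2) hold. If the root is in a piece, the walker follows a lap of radius $1/4$ about the root point and then goes to the trunk.

\smallskip
\emph{Entering a piece.} The walker runs freely, with restarts, until it reaches height $4$ at the entrance. This happens almost surely, however long the tube is, because each attempt succeeds with the same positive probability. All steps so far are ordinary.

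The walker then moves along height $4$ to angle $0$, climbs to height $6$, follows a lap, and descends to height $5$. The front now runs along this lap; let $Q$ be its length. By Lemma \ref{lap} it crosses narrow rectangles at angles $2$ and $6$ only once each. So it splits into two arcs, one staying away from angle $0$ and the other from angle $4$. The walker moves along height $5$ to the angle avoided by the longer arc, climbs to height $8$, and follows a lap there.

No triangle peeled during this climb and lap touches the longer arc. Yet none of its edges is active afterwards. So the whole arc was swallowed in one step, which has $|\Delta|\ge Q/2$.

\smallskip
\emph{Drawing the trunk.} The walker tours the trunk. It makes one excursion into each stub, during which it traces the crossbar. We take the order of the gaps to be the order of these excursions. All steps are still ordinary.

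\smallskip
\emph{Closing the gaps.} The walker tours the trunk again, without entering the stubs. For each gap in turn, it goes along the other half of the gap, passes through the crossbar, and returns. We choose the stub in each gap to be the half met first by the first tour. If the second tour meets the other halves in a different order, we use that order to index the $\Sigma_j$. The permutation between the two orders depends only on $M$ and our choices, and we build it into the rule; a prescribed permutation in (P2) does not affect Proposition \ref{count}.

Consider one gap, and only the triangles near its middle half. The new path crosses the traced crossbar. So there is a first step at which a newly peeled triangle meets a triangle of the stub. Before that step, some arc across the band misses $E$, so all steps are ordinary. That step adds an arc running once along the band. It is therefore essential, and \eqref{inv} holds for the next index. Its target is a side of a triangle peeled during the excursion into this stub. So the targets are distinct, they were all on the cycle at the first essential step of the stage, and their order of creation is known. This proves (P2).

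For $i\ge2$, let $\omega'$ be the part of the first segment of stage $i$ that follows the lap at height $6$. Only the front is peeled during $\omega'$, so
\begin{equation}\label{front}
P_i\le Q+\osc\omega'\le3\osc\omega'.
\end{equation}
This proves (P3). At the end, \eqref{inv} shows that all holes are annuli.

The routes have total length at most $Cg$. By Lemma \ref{follow}, every $\eps$-fine rooted surface $L$-modelled on $M$, with the given root position, is steered with probability at least $c^g$.

\subsection{Proofs of Proposition \ref{finecount} and Theorem \ref{upper}}
Fix the driving paths. To obtain a rule, we must name the fronts and the final pairing from the history alone. Attach to each cycle its oriented free homotopy class in $M$. Ordinary steps preserve these classes. On a steered surface, the classes after the $j$th essential step are the oriented boundary classes of $\Sigma_j$, which are distinct and known. The cycles unaffected by that step keep their classes, and the one or two new cycles take the remaining ones. So one bit for each essential step determines the class of every cycle. The classes determine the fronts and the pairing. Hence every steered surface obeys one of $2^n$ rules.

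Apply Proposition \ref{count}, average over the driving paths, and sum over root positions. We find that the surfaces in Proposition \ref{finecount} have at most $C^g(T/g)F_g(T)$ rootings in all. A fine surface has at least two vertices, so a spanning tree provides at least $\max(1,T/2+1-2g)\ge cT/g$ roots. This proves Proposition \ref{finecount}.

Theorem \ref{upper} for $r=1$ now follows from Lemma \ref{model} and Corollary \ref{reduction}. The general case follows from (T1). \qed

\section{Lower bounds}\label{slower}

In this section we prove Theorem \ref{lower}. The large parameter $v$ will be a small multiple of $T/g$.

\subsection{Spreading of vertices in genus two}
There are finitely many models of genus $2$. Identify each surface of genus $2$ with one of them, as in Lemma \ref{model}, and measure distances in the model.

\begin{lemma}\label{spread}
There is $\rho>0$ such that for every small $\eps$ there are $\eta,c>0$ with the following property. Let $\mathcal S$ be the set of $\eps$-fine surfaces of genus $2$ with between $v$ and $2v$ vertices such that
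\begin{enumerate}
\item[$(*)$] some piece contains eleven points, pairwise at least $\rho$ apart and none at height below $1/2$, each having at least $\eta v$ vertices within distance $\eps$.
\end{enumerate}
Then $\sum_{S\in\mathcal S}t_c^{|V(S)|}\ge cv^{5/2}$ for large $v$, where $V(S)$ is the vertex set.
\end{lemma}

\begin{proof}
By \eqref{gao} and Lemma \ref{rare}, for large $K$ at least half of the surfaces of each size have $D(S)\le2K$. Lemma \ref{refine} then gives the bound without $(*)$, with a constant depending on $\eps$. So it suffices to show, for $T\asymp v$, that at most $C(\eps)\sqrt\eta\,F_2(T)$ fine surfaces fail $(*)$.

If $(*)$ fails, then in each piece all but $u=C(\eps)\eta v$ vertices lie at height below $1/2$ or in ten balls of radius $\rho$. Root the surface, and adjust its identification as in Section \ref{sbrown}. Let $Y$ be the first piece explored. Let $W$ be a closed thin neighborhood of $\Gamma_Y$ and its crossbars, together with the heights $[5,8]$ at the entrance if the root is in a tube. If the root is in $Y$, add instead a thin neighborhood of the circle of radius $1/4$ and of its link to the trunk.

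Any ten points can be moved off $W$ by a bi-Lipschitz isotopy fixing the root point and all heights at most $1$. By compactness of $Y^{10}$, this can be done with uniform distortion and with a uniform final distance from $W$. So for a small universal $\rho$ we can change the identification to make the ten balls miss $W$. Then $W$ contains at most $u$ vertices. Section \ref{sbrown} applies to this identification, with a larger universal $L$. We compare with the count in Proposition \ref{count}, where $s\asymp1/v$.

If the root is in $Y$, then $n_1\ge2$, and on a steered surface all vertices found by $\omega^2$ lie in $W$. This segment does not begin a stage, so it needs no factor $e^{\delta\osc}$. By Lemma \ref{walk}(a) its contribution drops from $Cv^{3/4}$ to $Cu^{3/4}$.

If the root is in a tube, then the part $\omega'$ of $\omega^2$ in \eqref{front} has volume at most $u$. Reverse $\omega^2$, apply Lemma \ref{walk}(b), and sum over continuations. The segments allowing $P_2\ge x$ have total weight $\sum\nu e^{-sV}\le Cv^{3/4}e^{-cx/\sqrt u}$. So the contribution of the targets of stage $2$ drops from $Cv^{n_2/2}$ to $Cu^{n_2/2}$.

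In both cases we gain a factor $C\sqrt{u/v}$ or better, as required.
\end{proof}

\subsection{Hubs and bands}
A \emph{hub} consists of a driving path, a segment of volume at most $2v$ that can be performed starting from a root edge, and a \emph{mark}, which is one of the vertices added by the last step. Peeling along the walker with these steps builds a simply connected complex $H$. We give hubs the product of Wiener measure, the weight $\nu$, and counting measure. By Lemma \ref{walk}(c) and (d), for $0\le\delta\le v^{-1/2}$,
\begin{equation}\label{hubmass}
\int e^{\delta|\partial H|}\le Cv^{1/4}\sum_{V\le2v+2}\sum_PG(P,V)e^{\delta P}\le Cv^{3/4}.
\end{equation}
If $H$ is a closed disk with the root point in its interior, map that interior conformally to the unit disk, sending the root point to $0$. The \emph{core} of $H$ is the set $|z|\le\kappa$, for a small constant $\kappa$.

A \emph{band} consists of a driving path, a segment $\omega$ of volume at most $2v$, an integer $j\ge1$, and an infinite sequence $\omega'$ of steps. We use Wiener measure, $\nu$, counting measure, and the probability measure $\nu^{\mathbb N}$. A band joins a hub $H$ to a hub $H'$ as follows. Start its walker at the root point of $H$ and peel according to $\omega$. Give the next triangle as its apex the $j$th corner of $\partial H'$, in some canonical numbering. Then peel according to $\omega'$ until the walker reaches the core of $H'$. If these instructions can be carried out, the band is \emph{defined}, and we write $B$ for the added triangles. The union $H\cup B\cup H'$ is simply connected.

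Draw the complete graph $K_4$ in the plane and orient its edges. Let $\Gamma$ be a ribbon graph covering $K_4$, with the lifted cyclic orders and orientations. A \emph{configuration} assigns a hub to each vertex of $\Gamma$ and a band to each edge. Given a constant $A$, it is \emph{good} at a vertex if the following hold.
\begin{enumerate}
\item[(G1)] The hub there is a closed disk with the root point in its interior and perimeter at most $A\sqrt v$.
\item[(G2)] The three incident bands are defined. Each has $j\le A\sqrt v$ and adds at most $4v$ vertices. Each union $H\cup B\cup H'$ has perimeter at most $A\sqrt v$, and within it the two cores are at extremal distance at most $A$.
\item[(G3)] The three bands meet the boundary of the hub within three disjoint arcs, in the cyclic order prescribed by $\Gamma$.
\end{enumerate}
A configuration that is good everywhere glues up to a thickening of $\Gamma$. Suppose that $\Gamma$ has $k$ vertices and $e$ edges. Close up the thickening to a surface $S$, using holes of total perimeter $P$ with $m$ inner vertices. Since $P=2k+e+\sum\Delta$,
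\begin{equation}\label{weights}
t_c^{|V(S)|}=t_c^{2k}12^{2k+e}\cdot12^{-P}t_c^m\cdot\prod_{\text{steps used}}\nu.
\end{equation}

\begin{prop}\label{base}
There are $\kappa,A,c>0$ such that, for large $v$, the configurations on $K_4$ that are good everywhere have measure at least $cv^{21/2}$.
\end{prop}

\begin{proof}
Draw $K_4$ with long straight edges and vertices $z_1,\dots,z_4$. Choose points $z_i'$ with $|z_i'-z_i|=1/2$, and a point well inside each of the three bounded faces. For $S\in\mathcal S$, there is an orientation preserving embedding into $S$ of a disk containing this picture, which sends these eleven points to those in $(*)$. By compactness its bi-Lipschitz constant can be bounded in terms of $\rho$. We work in this chart and fix $\eps$ small enough for it.

Choose a root near each $z_i$ and a mark near each $z_i'$. There are at least $(\eta v)^8$ choices. Ask the $i$th walker to go out along a radius avoiding $z_i'$ and follow a lap around the unit circle about $z_i$. The mark is swallowed at the step where the peeled triangles close up around this circle. We stop there and obtain a hub $H_i$, which agrees with the unit disk about $z_i$ except near the circle. By Koebe's distortion theorem, for small $\kappa$ its core lies in $B(z_i,1/4)$ and contains $B(z_i,c)$, with $c$ independent of $\eps$.

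For each edge $z_iz_j$ take a thin rectangle along it, ending at distance $1/2$ from both endpoints. Explore from $H_i\cup H_j$. Ask the walker to go from $z_i$ to the rectangle, follow a lap around it, and then go along the edge to $z_j$. One step joins $H_j$, and all others are ordinary. This gives a band. The rectangle is swallowed, so the cores are at bounded extremal distance.

Apply Lemma \ref{lap} to three rectangles across $\partial H_i$, placed between the three edges at $z_i$. Each is crossed once, and these crossings remain exposed to the outside. They separate $\partial H_i$ into three arcs, and each band meets only its own arc. So (G3) holds and the bands are disjoint. The complement of the hubs and bands consists of three disks, each with at least $\eta v$ inner vertices, and a hole of genus $2$ with one boundary. All ten walkers behave as asked with probability at least $c$.

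Put $\delta=c/\sqrt v$ with $c$ small. We bound the sum of $12^{-p}t_c^m$ over the possible fillings of a hole of perimeter $p$. For each disk it is at most $Cv^{-5/4}$, by \eqref{disk}. For the last hole, which has at most $2v$ inner vertices, it is at most $Ce^{\delta p}v^{15/4}$. To see this, peel it, always in a hole that is not an annulus. After three essential steps only annuli remain, and there are boundedly many topological patterns. Each target has at most $p+3+\sum\osc$ choices, where the sum is over the three segments. Now apply \eqref{annulus} and Lemma \ref{walk}(a).

Let $\mathcal A$ be the set of configurations obtained. Let $Z$ be the sum of the four hub perimeters and the twelve oscillations in the bands, where each $\omega'$ is cut off at volume $2v$. On $\mathcal A$ we have $P\le Z+6$ and $j\le Z$ for all six integers $j$. For fixed driving paths, the steps, marks, integers and fillings determine the surface with its roots and marks. So Lemma \ref{spread} and \eqref{weights} give
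\[
\int_{\mathcal A}e^{\delta Z}\ge cv^{5/2}v^8=cv^{21/2}.
\]
On the other hand, summing over the six integers gives a factor at most $Z^6\le Cv^3e^{\delta Z}$. Hence \eqref{hubmass} and Lemma \ref{walk}(a),(b) give
\[
\int_{\mathcal A}e^{2\delta Z}\le Cv^3(v^{3/4})^4(v^{3/4})^6=Cv^{21/2}.
\]
For large $A$, the part of $\mathcal A$ where $Z+6\le A\sqrt v$ therefore has measure at least $cv^{21/2}$. These configurations are good.
\end{proof}

From now on restrict bands to $j\le A\sqrt v$. The space of hubs has mass at most $Cv^{3/4}$, and the space of bands has mass at most $Cv^{5/4}$. Since $4\cdot\frac34+6\cdot\frac54=\frac{21}2$, Proposition \ref{base} shows that both masses have exactly these orders. It also shows that, after normalizing both to probability measures, a configuration on $K_4$ is good everywhere with probability at least a constant $\alpha>0$.

\subsection{Passing to covers}

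\begin{lemma}\label{entropy}
If $\Gamma$ covers $K_4$ and has $k$ vertices, then independent hubs and bands form a configuration that is good everywhere with probability at least $\alpha^{Ck}$.
\end{lemma}

\begin{proof}
Number the vertices and edges of $K_4$ from $1$ to $10$. Each vertex or edge of $\Gamma$ carries a variable, whose \emph{color} is the number of its image. Goodness at a vertex is a constraint on seven variables of distinct colors, and each variable occurs in at most four constraints. Write $\mathcal D$ for relative entropy with respect to the product measure. It suffices to construct a random good configuration with $\mathcal D\le Ck\log(1/\alpha)$, since an event that carries a law with relative entropy $\mathcal D$ has probability at least $e^{-\mathcal D}$.

Let $y=(y_1,\dots,y_{10})$ be a configuration on $K_4$ conditioned to be good, so $\mathcal D(y)\le\log(1/\alpha)$. Sample the variables of $\Gamma$ in order of color. For a variable $x$ of color $i$, let $Z_x$ consist of $y_{i+1},\dots,y_{10}$ and the variables of lower color that share a constraint with $x$. Sample $x$ from the conditional law of $y_i$ given $Z_x$, independently of everything else given $Z_x$. Then $(x,Z_x)$ has the law of $(y_i,Z_x)$.

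Take a constraint with variables $x_1,\dots,x_7$ of colors $i_1<\dots<i_7$. By induction on $l$, the tuple $(x_1,\dots,x_l,y_{>i_l})$ has the law of $(y_{i_1},\dots,y_{i_l},y_{>i_l})$. So every constraint holds almost surely.

By the chain rule, the total relative entropy is at most $\mathcal D(y)+\sum_x\mathcal D(x\mid Z_x)$. Moreover
\[
\mathcal D(x\mid Z_x)=\mathcal D(y_i\mid Z_x)\le\mathcal D(y)+\sum_{x'}\mathcal D(x'\mid Z_{x'}),
\]
where $x'$ runs over the variables used, directly or indirectly, to sample $x$. There are boundedly many, all of lower color. By induction on the color, $\mathcal D(x\mid Z_x)\le C\log(1/\alpha)$.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}
Constants may now depend on $\ell$. The surface $X$ is within bounded distance of a triangulated surface with bounded degrees and $O(g)$ triangles \cite[\S2]{FKM}. Subdivide it barycentrically, color the triangles alternately black and white, and cut each white triangle into three from its center. The resulting equilateral surface $\Theta$ is still within bounded distance of $X$, and it is a branched cover of the tetrahedron. Its dual graph $\Gamma$ covers the planar $K_4$. Let $\Gamma$ have $k$ vertices, $e$ edges and $f\ge4$ faces. Then $g\le k\le Cg$, and the faces have bounded length.

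Put $v=c_1T/g$ with $c_1$ small. This is large if $T\ge Cg$. By Lemma \ref{entropy}, the good configurations on $\Gamma$ have measure at least $c^gv^{3k/4+5e/4}$. Each gives a thickening of $\Gamma$ with at most $Cgv$ vertices and $f$ cycles of length at most $C\sqrt v$.

\smallskip
\emph{Filling the faces.} Let $p_0$ be the length of a longest cycle. Fill every other cycle, of length $p$ say, by a disk with between $p^2$ and $2p^2$ inner vertices. Fill the longest so that the surface has exactly $T$ triangles. For small $c_1$, this last disk has $m\asymp T$ inner vertices, with $m\ge p_0^2$. By \eqref{disk}, the sum of $12^{-P}t_c^m$ over all fillings is at least
\[
c^g\sqrt{p_0}\,T^{-5/2}\prod p^{-5/2}\ge c^gv^{-5f/4-1}.
\]
Here we used $\sqrt{p_0}\,p^{-5/2}\ge p_0^{-2}\ge c/v$ for one of the other cycles. By \eqref{weights}, the expected number of surfaces obtained, with roots and marks labelled by the vertices of $\Gamma$, is at least
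\begin{equation}\label{decorated}
c^g\lambda^Tv^{3k/4+5e/4-5f/4-1}.
\end{equation}
The expectation is over the driving paths. Once these are fixed, the surface, its roots and its marks determine all the steps.

\smallskip
\emph{Multiplicity.} Fix a resulting surface $S$. Attach independent driving paths to each of its oriented edges, one for a hub and one for each possible outgoing band. For any labelled set of roots, the attached paths have the same law as before, so we may use them to compute the contribution of $S$ to \eqref{decorated}.

There are at most $\binom{3T}k4^k\le(Cv)^k$ choices for the unlabelled set of roots and their images in $K_4$. Each mark is among the first $2v+2$ vertices found from its root, which gives at most $(Cv)^k$ choices. These data determine the hubs. They then determine each band, including the hub at which it arrives. So they determine the labelling up to one of at most $k$ deck transformations of $\Gamma$. Thus $S$ contributes at most $(Cv)^{2k}$, and the number of distinct surfaces is at least
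\[
c^g\lambda^Tv^{-5(k-e+f)/4-1}\ge c^gF_g(T).
\]

\smallskip
\emph{Distance to $X$.} Mark $S$ by a homeomorphism $\Theta\to S$ that takes $\Gamma$ to a spine of its thickening. Let $\varrho$ be a conformal metric on $S$. By the length--area inequality, each hub contains a circle $|z|=r\in(\kappa,2\kappa)$ of squared $\varrho$-length at most $C\area_\varrho H$. By (G2), for each edge $b$ of $\Gamma$ some arc in $H\cup B\cup H'$ joins the cores and has squared length at most $C\area_\varrho(H\cup B\cup H')$. This arc meets both circles. Let $l_b$ be the total length of the arc and the two circles. Then $\sum l_b^2\le C\area_\varrho S$. Every closed edge path in $\Gamma$ is homotopic in $S$ to a curve whose length is at most the sum of the $l_b$ along it.

Define a conformal metric $\varrho'$ on $\Theta$ by multiplying the flat metric, on each triangle, by the sum of the $l_b$ within a fixed large flat distance. As degrees are bounded, $\area_{\varrho'}\Theta\le C\area_\varrho S$. Cut an essential closed curve in $\Theta$ into arcs of flat length between $1/4$ and $1/2$, and push each to a nearby path of bounded length in $\Gamma$. The sum of the $l_b$ along the resulting path is at most $C$ times the $\varrho'$-length of the curve. Hence $\Ext_S(\gamma)\le C\Ext_\Theta(\gamma)$ for every $\gamma$. By (T3), $\Phi(S)$ is within bounded distance of $\Phi(\Theta)$, and so within a distance $r_0(\ell)$ of $X$. \qed

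\subsection{Proofs of Corollary \ref{total} and Theorem \ref{simple}}
There are at most $C^gg^{2g}$ triangulations of genus $g$ with bounded degrees and $O(g)$ triangles \cite[\S2]{FKM}. A model is described by such a triangulation with a bounded label on each triangle, so there are at most $C^gg^{2g}$ models. Lemma \ref{model}, Proposition \ref{finecount} and Corollary \ref{reduction} give $\N(T,\M_g)\le C^gg^{2g}F_g(T)$.

For the reverse inequality we may assume that $g$ is large, by \eqref{gao}. Fix a small $\ell$. By \cite[Theorem 1.1]{FKM}, covering the $\ell$-thick part takes at least $c^gg^{2g}$ balls of radius $3r_0$. So it contains the centers of that many disjoint balls of radius $r_0$. Theorem \ref{lower} gives $\N(T,\M_g)\ge c^gg^{2g}F_g(T)$ for $T\ge Cg$. For $T\le Cg$ the same bound follows from the estimate $\N(T,\M_g)=T^{2g}e^{O(T)}$ of \cite[Theorem 3]{BL}.

Dividing the bounds of Theorems \ref{upper} and \ref{lower} by $\N(T,\M_g)$ completes both proofs. \qed

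\end{document}
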